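\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\p}{\mathfrak p}
\newcommand{\Fr}{\mathsf F}
\newcommand{\Sh}{\mathsf S}
\newcommand{\red}{\mathrm{red}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spc}{Spc}
\newcommand{\Specinv}{\Spec^{\mathrm{inv}}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stable}{Stable}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
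\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Modules over the Steenrod algebra at every prime]{Tensor triangular geometry of modules over the Steenrod algebra at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Balmer spectrum, and with it the thick subcategories, of the compact stable category of comodules over the mod $p$ dual Steenrod algebra and over each of its quotient Hopf algebras, for every prime $p$. At odd primes we give explicit equations for the spectrum. The classification is a case of a theorem on all connected graded-commutative Hopf algebras of finite type whose field-valued points have no $p$-torsion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The nilpotence theorem of Devinatz, Hopkins, and Smith \cite{DHS} led to a classification of the thick subcategories of finite spectra \cite{HS}. Modular representation theory has parallel classifications for finite groups \cite{BCR}, finite group schemes \cite{FP,BIKP18}, and unipotent finite supergroup schemes \cite{BIKP22}. Hovey and Palmieri \cite{HP} treated the finite sub-Hopf algebras of the mod $2$ Steenrod algebra. These algebraic results all concern finite-dimensional Hopf algebras.

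Let $A$ be the mod $p$ dual Steenrod algebra, and let $D=A/(\xi_1^p,\xi_2^{p^2},\ldots)$. For $p=2$, Palmieri \cite{Pal99,Pal01} proved nilpotence and periodicity theorems in the category $\Stable(A)$ and computed the cohomology of $D$ up to $F$-isomorphism. From these results Litterell \cite{Lit} deduced that the Balmer spectrum of $\Stable(A)^c$ is the space of invariant prime ideals in the cohomology of $D$.

Less is known for odd $p$, where the elementary quotients of $A$ fail to detect nilpotence \cite{Wil}. Palmieri \cite{Pal26}, using a computation of Burklund, Levy, and Pstr\k{a}gowski, recently showed that $D$ detects nilpotence, as do its quotients with bounded profile function. He also showed that the cohomology of $A$ is $F$-isomorphic to the invariants in the cohomology of $D$, and he proved the same results for quotients of $A$. These theorems do not classify thick subcategories or compute the cohomology of $D$. We do both, the latter up to $F$-isomorphism.

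\begin{thm}\label{main:A}
Let $p$ be any prime, let $B$ be any quotient Hopf algebra of $A$, and put $D_B=B/(\xi_1^p,\xi_2^{p^2},\ldots)$. Then
\[\Spc(\Stable(B)^c)\cong\Specinv(\Ext^{**}_{D_B}(\FF_p,\FF_p)).\]
The thick subcategories of $\Stable(B)^c$ therefore correspond bijectively to the Thomason subsets of this space.
\end{thm}

Here $\Specinv$ is the space of bihomogeneous primes invariant under the coaction of the reduced Hopf algebra $B_\red$. Litterell's theorem is the case $p=2$, $B=A$.

For odd $p$, let $R_B$ be the commutative $\FF_p$-algebra with generators
\begin{align*}
a_i&\quad (\tau_i\ne0\text{ in }B), & |a_i|&=(1,\,2p^i-1),\\
b_{t,s}&\quad (0\le s<t,\ \xi_t^{p^s}\neq0\text{ in }B), & |b_{t,s}|&=(2,\,2p^{s+1}(p^t-1)),
\end{align*}
and the following relations, in which any symbol that is not a generator stands for zero:
\begin{align}
\sum_{0<i<n}\left(b_{n-i,s+i}^{p^j}\,b_{i,s+j}-b_{n-i,s+i+j}\,b_{i,s}^{p^j}\right)&=0 &&(n\ge2,\ s\ge0,\ j\ge1),\label{R1}\\
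\sum_{0\le i<n}b_{n-i,i+j}\,a_i^{p^{j+1}}&=0 &&(n\ge1,\ j\ge0).\label{R2}
\end{align}
It carries a coaction given by matrix conjugation; see \eqref{coaction}.

\begin{thm}\label{main:R}
For $p$ odd, the rings $\Ext^{**}_{D_B}(\FF_p,\FF_p)$ and $R_B$ have isomorphic perfections, compatibly with bigradings and coactions. Hence
\[\Spc(\Stable(B)^c)\cong\Specinv(R_B).\]
\end{thm}

A classification of this shape depends on only one property of $A$. Call a Hopf algebra $\Gamma$ over $k$ \emph{torsion-free} if, for every field $K\supseteq k$, the group of ungraded algebra maps $\Gamma\to K$ has no element of order $p$. Call it \emph{locally finite} if it is a union of finite-dimensional sub-Hopf algebras.

\begin{thm}\label{main:G}
Let $\Gamma$ be a connected graded-commutative Hopf algebra of finite type over a perfect field $k$ of characteristic $p$. The following are equivalent.
\begin{enumerate}[(i)]
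\item $\Gamma$ is torsion-free.
\item There is a locally finite conormal quotient $D$ of $\Gamma$ for which restriction induces a homeomorphism
\[\Specinv(\Ext^{**}_D(k,k))\cong\Spc(\Stable(\Gamma)^c).\]
\item There is a locally finite quotient $D$ of $\Gamma$ for which the map $\Spc(\Stable(D)^c)\to\Spc(\Stable(\Gamma)^c)$ is surjective.
\end{enumerate}
\end{thm}

The proof has two main ingredients. The first is a nilpotence theorem for every $\Gamma$, torsion-free or not (Theorem \ref{thm:nil}). It uses ungraded quotients over a large field, and it extends to infinite dimensions the method of Serre \cite{Ser}, Wilkerson \cite{Wil}, Suslin--Friedlander--Bendel \cite{SFBb}, Bendel \cite{Ben}, and Benson--Iyengar--Krause--Pevtsova \cite{BIKP21}. The second is a construction of objects with prescribed invariant support (Proposition \ref{prop:realize}). It uses Jeff Smith's symmetric group idempotents and needs no periodicity theorem. We combine the two as Litterell does in \cite{Lit}. Theorem \ref{main:R} also uses the work of Drupieski and Kujawa \cite{DK} on finite supergroups. The three theorems are logically independent of \cite{Pal26}.

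Section 2 fixes notation. Section 3 deduces the locally finite case from the known finite-dimensional one. Section 4 proves the nilpotence theorem, and Section 5 constructs $D$. Theorems \ref{main:A} and \ref{main:G} are proved in Section 6, and Theorem \ref{main:R} in Section 7. An appendix recalls Smith's idempotents.

\subsection{Conventions}
The field $k$ is perfect of characteristic $p>0$. The letters $\Gamma$ and $D$ denote connected graded-commutative Hopf algebras of finite type over $k$. We write $\Gamma^+$ for the augmentation ideal and $\Gamma\langle n\rangle$ for the sub-Hopf algebra generated in degrees at most $n$. Comodules are left comodules, and homogeneous means bihomogeneous.

For a field $K\supseteq k$, we write $\Gamma_K$ for the Hopf superalgebra $\Gamma\otimes K$, which remembers only the parity of the grading. Its quotients need not be $\ZZ$-graded. When $p=2$, all elements count as even.

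\section{Preliminaries}

\subsection{Tensor triangular geometry}
Let $\cK$ be an essentially small rigid tt-category with unit $\one$. Its thick tensor ideals are radical, and they correspond to the Thomason subsets of the spectrum $\Spc(\cK)$ \cite{Bal05}. The sets $\supp(X)=\{\cP:X\notin\cP\}$ form a basis of closed sets. The comparison map $\rho$ of \cite{Bal10} sends $\cP$ to the homogeneous prime ideal of the graded endomorphism ring of $\one$ whose homogeneous elements are the $x$ with $\cone(x)\notin\cP$.

A morphism $f$ is \emph{nilpotent on} an object $X$ if $f^{\otimes n}\otimes X=0$ for some $n$, and \emph{nilpotent} if it is nilpotent on $\one$. For a finite sequence $\mathbf y=(y_i)$ of homogeneous endomorphisms of $\one$, put $\Kos(\mathbf y)=\bigotimes_i\cone(y_i)$.

\begin{lem}\label{lem:tt}
Let $x$ be a homogeneous endomorphism of $\one$.
\begin{enumerate}[(a)]
\item The objects on which a given morphism is nilpotent form a thick tensor ideal.
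\item The thick tensor ideal generated by $Y$ consists of the objects on which the fiber map $F\to\one$ of the coevaluation $\one\to Y^\vee\otimes Y$ is nilpotent.
\item $x^2\otimes\cone(x)=0$.
\item If $s:\one\to Y$ satisfies $s\otimes\cone(x)=0$, then $s$ is divisible by $x$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a)--(c), see \cite[\S2]{Bal10}. In (d), the composite $\one\to Y\to Y\otimes\cone(x)$ factors through $s\otimes\cone(x)$ and so vanishes. Hence $s$ lifts along $Y\otimes x$.
\end{proof}

A tt-functor \emph{detects nilpotence} if each morphism that it kills is nilpotent. Such a functor out of $\cK$ induces a surjection on spectra \cite[Theorem 1.3]{Bal18}.

\subsection{Stable categories of comodules}\label{sub:comod}
Let $\Stable(\Gamma)$ be the homotopy category of complexes of injective graded comodules \cite{Pal01}. Its compact part is the bounded derived category of finite-dimensional graded comodules, which we denote by $\cK(\Gamma)$. This category is rigid and idempotent complete. Thick subcategories are taken to be closed under internal shifts. They are then tensor ideals, since the shifts of $\one$ generate. Write $[X,Y]$ for the bigraded morphisms and $H(\Gamma)=[\one,\one]=\Ext^{**}_\Gamma(k,k)$.

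We use the same notation for a quotient $\Theta$ of $\Gamma_K$, with $\ZZ/2$-graded comodules. Morphisms are computed by cobar complexes. They therefore have countable dimension, and they commute with field extension and with filtered colimits of Hopf algebras or of coefficients. In particular, $\cK(\Gamma)\to\cK(\Gamma_K)$ is faithful.

Let $\Phi\subseteq\Gamma$ be a graded sub-Hopf algebra and let $D=\Gamma/(\Phi^+)$ be the associated conormal quotient. Then $\Phi=\Gamma\,\Box_D\,k$, and $\Gamma$ is injective over $D$ \cite{MM}. If $J$ is an injective resolution of $X\in\cK(\Gamma)$, its $D$-primitives $J^D$ form a subcomplex of $\Gamma$-comodules on which the coaction takes values in $\Phi$. This complex computes $[\one,X|_D]$, which is thus a $\Phi$-comodule, naturally in $X$. For $X=\one$ we obtain the comodule algebra structure on $H(D)$ induced by conjugation.

By Borel's structure theorem \cite{MM}, the quotient $\Gamma_\red$ of $\Gamma$ by its nilradical is a polynomial algebra. It is also a Hopf algebra. Let
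\[\psi:H(D)\to\Gamma_\red\otimes H(D)\]
be the induced coaction. A homogeneous prime $\p$ is \emph{invariant} if $\psi(\p)\subseteq\Gamma_\red\otimes\p$. The invariant primes form the subspace $\Specinv(H(D))$ of $\Spec^h(H(D))$. If $\Phi$ is reduced, as it is for $A\to D_A$, this is the same as invariance under $\Phi$.

\subsection{The Steenrod algebra}
For $p$ odd, $A=\FF_p[\xi_1,\xi_2,\ldots]\otimes\Lambda(\tau_0,\tau_1,\ldots)$, where $|\xi_n|=2(p^n-1)$, $|\tau_n|=2p^n-1$, $\xi_0=1$, and
\[\Delta\xi_n=\sum_{i=0}^n\xi_{n-i}^{p^i}\otimes\xi_i,\qquad \Delta\tau_n=\tau_n\otimes1+\sum_{i=0}^n\xi_{n-i}^{p^i}\otimes\tau_i.\]
For $p=2$, omit the $\tau_n$ and halve the degrees. Every graded quotient Hopf algebra of $A$ is obtained by killing a set of elements $\xi_t^{p^s}$ and $\tau_i$ \cite{AM}.

\begin{lem}\label{lem:Atf}
The Hopf algebras $A$ and $\FF_p[\xi_1,\xi_2,\ldots]$ are torsion-free.
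\end{lem}

\begin{proof}
In both cases the $K$-points are the additive power series $x+\sum_{i\ge1}c_ix^{p^i}$ under composition. Additive power series form a ring of characteristic $p$ under sum and composition. Comparing lowest terms shows that it has no zero divisors. Hence $g^p=1$ gives $(g-1)^p=0$, and so $g=1$.
\end{proof}

The same argument, in the completed dual of $\Gamma$, applies whenever the dual algebra has no zero divisors over any extension field. Shuffle algebras on even generators and $H_*(BU;\FF_p)$ are examples.

\section{Locally finite Hopf algebras}

Note that $D$ is locally finite exactly when its elements of positive degree are nilpotent. For $X\in\cK(D)$, put
\[I(X)=\ker(H(D)\to[X,X]),\qquad\sigma(X)=V(I(X))\subseteq\Spec^h(H(D)).\]
By Lemma \ref{lem:tt}(a), the objects $X$ with $\p\notin\sigma(X)$ form a thick subcategory for each $\p$.

\begin{thm}[Benson--Iyengar--Krause--Pevtsova]\label{thm:BIKP}
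If $D$ is finite-dimensional and $\sigma(X)\subseteq\sigma(Y)$, then $X\in\thick(Y)$.
\end{thm}

\begin{proof}
Consider the unipotent finite supergroup scheme $\Spec D_k$. Cohomological support gives a bijection between the localizing subcategories of its stable module category that are closed under parity change and the subsets of $\operatorname{Proj}H(D_k)$. This is \cite[Theorem 1.1]{BIKP22} for $p$ odd, and the main theorem of \cite{BIKP18} for $p=2$.

Our hypothesis says that $I(Y)\subseteq\sqrt{I(X)}$, a condition that does not involve the internal grading. Passing to compact objects, we find that $X$ lies in the thick subcategory generated by $Y$ in $\cK(D_k)/\thick(D_k)$. If $Y=0$, then $X=0$. Otherwise $Y\otimes D_k$ is a nonzero sum of shifts of $D_k$, so $X\in\thick(Y)$ in $\cK(D_k)$. Lemma \ref{lem:tt}(b) and faithfulness give the same conclusion in $\cK(D)$.
\end{proof}

\begin{prop}\label{prop:lf}
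If $D$ is locally finite, then $\rho:\Spc(\cK(D))\to\Spec^h(H(D))$ is a homeomorphism carrying $\supp(X)$ onto $\sigma(X)$.
\end{prop}

\begin{proof}
We claim that $\sqrt{I(\Kos(\mathbf y))}=\sqrt{(\mathbf y)}$ for all $\mathbf y$, and that every $X$ satisfies $\thick(X)=\thick(\Kos(\mathbf y))$ for some $\mathbf y$.

If $D$ is finite-dimensional, then $H(D)$ is Noetherian \cite{Wil} and each $[\one,X]$ is finitely generated. The first claim follows from Lemma \ref{lem:tt}(c) and Nakayama's lemma. The second follows from Theorem \ref{thm:BIKP}, with $\mathbf y$ generating $I(X)$. In general, every object and morphism comes from some $D\langle n\rangle$, and morphism groups commute with the colimit over $n$. Both claims therefore pass to $D$.

With $X$ and $\mathbf y$ as above, $\supp(X)=\rho^{-1}(V(\mathbf y))=\rho^{-1}(\sigma(X))$. Supports separate points and generate the topology, so $\rho$ is an embedding. The claims also give $\sigma(X\otimes X')=\sigma(X)\cap\sigma(X')$. Hence $\{X:\p\notin\sigma(X)\}$ is prime for each $\p$, and $\rho$ sends it to $\p$.
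\end{proof}

\section{Almost elementary quotient Hopf algebras}

\begin{defn}
A quotient Hopf superalgebra of $\Gamma_K$ is \emph{almost elementary} if each of its purely even sub-Hopf algebras is generated by primitive elements.
\end{defn}

In this section $K\supseteq k$ is an uncountable algebraically closed field and $\Theta$ is a quotient of $\Gamma_K$. Our aim is to show that the almost elementary quotients jointly detect nilpotence.

An even primitive $\lambda\in\Theta$ defines classes $h_j(\lambda)=[\lambda^{p^j}]\in H^1(\Theta)$ for $j\geq0$. Let $x_j(\lambda)\in H^2(\Theta)$ be the class of
\[\sum_{0<i<p}\tfrac1p\tbinom pi\,\lambda^{ip^j}\otimes\lambda^{(p-i)p^j}.\]
It is additive in $\lambda$, and $x_j(c\lambda)=c^{p^{j+1}}x_j(\lambda)$ for $c\in K$. When $p=2$ it equals $h_j(\lambda)^2$.

We begin with a version of the Quillen--Venkov lemma \cite{QV} that allows $\lambda$ to be transcendental.

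\begin{lem}\label{lem:QV}
If $f:\one\to Y$ in $\cK(\Theta)$ vanishes over $\Theta/(\lambda)$, then $f$ is nilpotent on $\Kos(x_0(\lambda),\ldots,x_r(\lambda))$ for some $r$.
\end{lem}

\begin{proof}
The comodule $\Theta$ is injective over $\Theta/(\lambda)$, and $\Theta\,\Box_{\Theta/(\lambda)}\,K$ is the subalgebra $K[\lambda]$ \cite{Tak,Mas}. By change of rings, the composite $\one\to Y\to K[\lambda]\otimes Y$ is zero.

Let $K[z]$ be polynomial on an even primitive $z$, and let $L_r$ be the span of the $z^i$ with $i<p^r$. Regard $L_r$ as a $\Theta$-comodule through $z\mapsto\lambda$. If $\lambda$ is transcendental, then $K[\lambda]=\bigcup_rL_r$. Otherwise its minimal polynomial is additive, and $K[\lambda]\cong L_r$ for some $r$. In both cases $\one\to L_r\otimes Y$ is zero for some $r$. Thus $f$ factors through $\phi\otimes Y$, where $\phi:F=(L_r/K)[-1]\to\one$ is the fiber of $\one\to L_r$.

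It suffices to show that $\phi$ is nilpotent on $Q=\Kos(x_0,\ldots,x_r)$. We may do this over $K[z]$, graded by giving $z$ weight one. The cohomology of $K[z]$ is free over $K[x_0,x_1,\ldots]$ on the products of distinct $h_j$. Here $h_j$ has bidegree $(1,p^j)$ and $x_j$ has bidegree $(2,p^{j+1})$. Therefore $[\one,Q]=H(K[z])/(x_0,\ldots,x_r)$ vanishes in the bidegrees $(s,w)$ with $w<p^{r+1}s-c$, for some constant $c$. Since $Q$ is finitely built from $\one$, the same is true of $[Q,Q]$ with another constant.

The object $F^{\otimes n}$ is built from copies of $\one$ in cohomological degree $n$ and weights at most $np^r$. For large $n$ we have $[Q,Q]^{n,w}=0$ for all $w\le np^r$, so every degree zero map $F^{\otimes n}\otimes Q\to Q$ vanishes.
\end{proof}

Next we attach a point to each morphism that is not nilpotent. The counting step is Amitsur's trick from the proof of the Nullstellensatz over an uncountable field.

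\begin{lem}\label{lem:point}
Let $U$ be the even part of $H^2(\Theta)$, and let $f$ be a morphism of $\cK(\Theta)$ that is not nilpotent. There is a homogeneous prime $\p$ of $H(\Theta)$ such that
\begin{enumerate}[(i)]
\item $U\cap\p$ has codimension at most one in $U$;
\item $f$ is not nilpotent on $\Kos(\mathbf y)$ for any finite sequence $\mathbf y$ in $\p$.
\end{enumerate}
\end{lem}

\begin{proof}
For a set $S$ of morphisms, let $S^\otimes$ consist of the finite tensor products of its members, with repetition allowed. Call $S$ \emph{persistent} if no member of $S^\otimes$ is zero. We identify objects with their identity maps. By duality, we may replace any morphism by its adjoint with source $\one$.

\emph{Step 1. If $S$ is persistent and $x\in H(\Theta)$ is homogeneous, then $S\cup\{x\}$ or $S\cup\{\cone(x)\}$ is persistent.}
Otherwise there are $s\in S^\otimes$ and $n$ with $x^ns=0$ and $s\otimes\cone(x)^{\otimes n}=0$. By Lemma \ref{lem:tt}(a), $s$ is nilpotent on $\cone(x)$ and hence on $\cone(x^n)$. By Lemma \ref{lem:tt}(d), some $s^{\otimes m}$ is divisible by $x^n$. Then $s^{\otimes(m+1)}=0$, a contradiction.

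Every persistent set lies in a maximal one. Let $S$ be maximal, so that $S=S^\otimes$. The objects outside $S$ are those on which some member of $S$ is nilpotent, and they form a prime tensor ideal. Let $\p_S$ be its image under $\rho$. Step 1 and Lemma \ref{lem:tt}(c) give
\[x\in\p_S\iff\cone(x)\in S\iff x\notin S.\]

\emph{Step 2. If $S$ is countable and persistent, $u\in S\cap U$, and $a\in U$, then $S\cup\{\cone(a-cu)\}$ is persistent for some $c\in K$.}
Suppose not. For each $c$, some $s\in S^\otimes$ then satisfies $s\otimes\cone(a-cu)=0$. A single $s:\one\to Y$ serves for uncountably many $c$, and for these we can write $s=(a-cu)w_c$ with $w_c\in[\one,Y]$. This space has countable dimension, so there is a nontrivial relation $\sum_id_iw_{c_i}=0$ with distinct $c_i$. Multiplying by $\prod_i(a-c_iu)$ gives
\[q(a,u)s=0,\qquad q(a,u)=\sum_id_i\prod_{j\ne i}(a-c_ju).\]
Evaluation at the points $(c_i,1)$ shows that the binary form $q$ is nonzero. Choose a maximal persistent $S'\supseteq S$. Then $q(a,u)\in\p_{S'}$ and $u\notin\p_{S'}$. Since $q$ splits into linear factors, some $a-cu$ lies in $\p_{S'}$. Its cone lies in $S'$, contrary to our supposition.

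\emph{Step 3.} Let $u_1,u_2,\ldots$ span $U$. If $\{f,\cone(u_1),\cone(u_2),\ldots\}$ is persistent, call this set $S$. Otherwise Step 1 shows that $\{f,u_n\}$ is persistent for some $n$. Repeated use of Step 2 then gives scalars $c_i$ for which
\[S=\{f,u_n\}\cup\{\cone(u_i-c_iu_n):i\ge1\}\]
is persistent. In either case, take $\p=\p_{S'}$ for a maximal persistent $S'\supseteq S$.
\end{proof}

We also need the Steenrod operations on the cohomology of a purely even commutative Hopf algebra; see \cite[\S11]{May} and \cite[\S1]{SFBb}. They are natural, additive, and Frobenius-semilinear, and they satisfy the Cartan formula. We index them so that $P^0$ is induced by the $p$th power map. For $p$ odd, with a suitable choice of sign for $\beta$,
\[P^0h_j=h_{j+1},\quad\beta P^0h_j=x_j,\quad P^0x_j=x_{j+1},\quad P^1x_j=x_j^p,\]
and all other $P^i$ and $\beta P^i$ vanish on these classes. For $p=2$ we have $Sq^0h_j=h_{j+1}$ and $Sq^1h_j=h_j^2$.

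\begin{thm}\label{thm:nil}
A morphism of $\cK(\Gamma)$ is nilpotent if it is nilpotent over every almost elementary quotient of $\Gamma_K$.
\end{thm}

\begin{proof}
By duality it suffices to consider $f:\one\to Y$. Suppose that $f$ is not nilpotent. Then it is not nilpotent over $\Gamma_K$. Morphism groups commute with filtered colimits, so Zorn's lemma gives a quotient $\Theta$ of $\Gamma_K$ such that $f$ is not nilpotent over $\Theta$ but is nilpotent over each proper quotient of $\Theta$. We show that $\Theta$ is almost elementary.

Take $\p$ as in Lemma \ref{lem:point}. If $U\subseteq\p$, let $\chi:U\to K$ be zero. Otherwise fix $u\in U\smallsetminus\p$ and define $\chi$ by $y\equiv\chi(y)u\pmod\p$. Any homogeneous polynomial relation among elements of $U$ is then satisfied by their images under $\chi$. Define linear forms on the even primitives of $\Theta$ by
\[\ell_e(\lambda)=\chi(x_e(\lambda))^{1/p^{e+1}}\qquad(e\ge0).\]
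If $\lambda\neq0$, a tensor power of $f$ vanishes over $\Theta/(\lambda)$. By Lemmas \ref{lem:QV} and \ref{lem:point}(ii), some $x_e(\lambda)$ lies outside $\p$. Thus
\begin{equation}\label{separate}
\bigcap_{e\ge0}\ker\ell_e=0.
\end{equation}

Let $\Theta'\subseteq\Theta$ be a purely even sub-Hopf algebra, and let $E\subseteq\Theta'$ be generated by its primitives. Suppose that $E\ne\Theta'$. Choose $y\in\Theta'^+\smallsetminus E$ as low as possible in the filtration induced by the degree in $\Gamma$. Its reduced coproduct lies in $E^+\otimes E^+$ and defines a class $\alpha\in H^2(E)$ that maps to zero in $H^2(\Theta')$. We have $\alpha\ne0$, since otherwise $y$ would differ from a primitive by an element of $E$.

Choose an ordered basis $(\lambda_i)$ of the primitives of $E$. The monomials in the $\lambda_i$ with exponents less than $p$ span $E$. They are independent, because a map of connected coalgebras that is injective on primitives is injective. As a coalgebra, $E$ is therefore a tensor product of copies of $K[z]/(z^p)$. The K\"unneth theorem gives a finite expression
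\[\alpha=\sum_{i<j}c_{ij}h_0(\lambda_i)h_0(\lambda_j)+x_0(\mu)\]
with $\mu$ primitive.

Fix $e\ge0$ and $n\ge1$, and operate on the relation $\alpha=0$ in $H(\Theta')$. For $p$ odd, apply in turn $(P^0)^e$, then $\beta P^0$, then $P^{p^i}$ for $i=0,\ldots,n-2$, and finally $\beta P^{p^{n-1}}$. For $p=2$, apply $(Sq^0)^e$, then $Sq^1,Sq^2,\ldots,Sq^{2^{n-1}}$, and square the result. In both cases we obtain
\[\sum_{i<j}c_{ij}^{p^{e+n+1}}\left(x_e(\lambda_i)^{p^n}x_{e+n}(\lambda_j)-x_{e+n}(\lambda_i)x_e(\lambda_j)^{p^n}\right)=0.\]
Applying $\chi$ and taking $p^{e+n+1}$th roots gives
\[\sum_{i<j}c_{ij}\left(\ell_e(\lambda_i)\ell_{e+n}(\lambda_j)-\ell_{e+n}(\lambda_i)\ell_e(\lambda_j)\right)=0.\]
By \eqref{separate}, the $\ell_e$ span the dual of any finite-dimensional space of even primitives. Hence $\sum c_{ij}\lambda_i\wedge\lambda_j=0$, and all $c_{ij}$ vanish.

Now $x_0(\mu)=0$ in $H(\Theta')$. Applying $P^0$ or $Sq^0$ repeatedly gives $x_e(\mu)=0$ for all $e$, so $\mu=0$ by \eqref{separate}. This contradicts $\alpha\neq0$.
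\end{proof}

\section{The quotient Hopf algebra $D$}

\begin{defn}
Let $\Phi\subseteq\Gamma$ be a purely even graded sub-Hopf algebra. The quotient $D=\Gamma/(\Phi^+)$ is \emph{admissible} if it is locally finite and, for every field $K\supseteq k$, every almost elementary quotient of $\Gamma_K$ is a quotient of $D_K$.
\end{defn}

By Theorem \ref{thm:nil}, restriction to an admissible quotient detects nilpotence.

\begin{prop}\label{prop:adm}
A torsion-free $\Gamma$ has an admissible quotient.
\end{prop}

\begin{proof}
The $p$th powers of even elements form a purely even graded sub-Hopf algebra $\Gamma'\subseteq\Gamma$. It has the same group of points as $\Gamma$ over any algebraically closed field. Let $\mathfrak a\subseteq\Gamma'$ be the ideal of the closed subscheme $\{g:g^p=1\}$ of $\Spec\Gamma'$. By hypothesis, $\sqrt{\mathfrak a}=\Gamma'^+$.

The image of $\Gamma'_K$ in an almost elementary quotient is primitively generated. Its group scheme embeds in a product of additive groups and is thus killed by $p$. Hence $\mathfrak a$ maps to zero in that quotient.

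For each $n$, choose $r_n\ge1$ such that $\gamma^{p^{r_n}}\in\mathfrak a$ for all even homogeneous $\gamma$ with $0<|\gamma|\le n$. These powers generate a sub-Hopf algebra, namely the $r_n$th Frobenius image of $\Gamma\langle n\rangle$. Let $\Phi$ be generated by all of these sub-Hopf algebras. Then $\Gamma/(\Phi^+)$ is admissible.
\end{proof}

For the Steenrod algebra we can name an admissible quotient. Write $x\wedge y=x\otimes y-y\otimes x$.

\begin{lem}\label{lem:wedge}
Let $\xi_1,\xi_2,\ldots$ be nilpotent elements, not all zero, of a commutative algebra over a field of characteristic $p$. Suppose that
\begin{equation}\label{wedge}
\sum_{0<i<n}\xi_i\wedge\xi_{n-i}^{p^i}=0\qquad\text{for all }n.
\end{equation}
If $m$ is least with $\xi_m\ne0$, then $\xi_j^{p^j}=0$ and $\xi_j^{p^{2m}}=0$ for all $j$.
\end{lem}

\begin{proof}
Put $x=\xi_m$ and let $h$ be least with $x^{p^h}=0$. The elements $x,x^p,\ldots,x^{p^{h-1}}$ are linearly independent. Their span $V$ is closed under $p$th powers and killed by $p^h$th powers. For $n=2m$, relation \eqref{wedge} makes $x^{p^m}$ a scalar multiple of the nilpotent element $x$. Hence $x^{p^m}=0$, that is, $h\le m$.

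If $\xi_j^{p^m}=0$ for all $j$, we are done. Otherwise let $t>m$ be least with $\xi_t^{p^m}\ne0$, and put $\eta_d=\xi_{t+d}^{p^m}$ for $d\geq 0$. For $n=m+t+d$, relation \eqref{wedge} reads
\[\sum_{i=0}^d\xi_{m+i}\wedge\eta_{d-i}^{p^i}=0.\]
The case $d=0$ gives $\eta_0=cx$ with $c\ne0$.

We show by induction on $d$ that $\eta_d\in V$, and that $\xi_{m+d}\in V$ if $d<h$. Let $d\ge1$. By induction, a term with $0<i<d$ lies in $V\otimes V$ if $i<h$ and vanishes if $i\ge h$. Reducing the second tensor factor modulo $V$ therefore leaves
\[x\otimes\overline{\eta_d}=c^{p^d}x^{p^d}\otimes\overline{\xi_{m+d}}.\]
If $d<h$, then $x$ and $x^{p^d}$ are independent, so both residues vanish. If $d\ge h$, the right side is zero, so $\overline{\eta_d}=0$. This completes the induction.

Since $\xi_t^{p^m}\neq0$, we have $\xi_t\notin V$, and so $t\ge m+h$. For $j\ge t$ we get $\xi_j^{p^{m+h}}=\eta_{j-t}^{p^h}=0$, where $m+h\le\min(j,2m)$. For $m\le j<t$ we have $\xi_j^{p^m}=0$.
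\end{proof}

\begin{prop}\label{prop:DB}
For every quotient Hopf algebra $B$ of $A$, the quotient $D_B$ is admissible.
\end{prop}

\begin{proof}
Take $\Phi$ to be the image in $B$ of the sub-Hopf algebra $\FF_p[\xi_1^p,\xi_2^{p^2},\ldots]$. Clearly $D_B$ is locally finite. In an almost elementary quotient of $B_K$, the $\xi_j$ generate a primitively generated Hopf algebra $E$. The group scheme $\Spec E$ is killed by $p$, so by Lemma \ref{lem:Atf} its only field-valued point is the identity. The $\xi_j$ are therefore nilpotent in $E$. Cocommutativity of $E$ gives \eqref{wedge}, and Lemma \ref{lem:wedge} shows that $\xi_j^{p^j}=0$ in $E$.
\end{proof}

This gives a new proof, for maps between compact objects, that $D_B$ detects nilpotence. That result is due to Palmieri \cite{Pal99,Pal01,Pal26}.

\section{Torsion-free Hopf algebras}

Fix an admissible quotient $D=\Gamma/(\Phi^+)$ and put $H=H(D)$. For $X\in\cK(\Gamma)$, abbreviate $I(X|_D)$ and $\sigma(X|_D)$ to $I(X)$ and $\sigma(X)$. Restriction and Proposition \ref{prop:lf} give a continuous map
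\[\pi:\Spec^h(H)\to\Spc(\cK(\Gamma)),\qquad\pi(\p)=\{X:I(X)\not\subseteq\p\}.\]
The first lemma uses Landweber's operation $\p\mapsto\p^*$ \cite{Lan}, as in \cite{Lit}.

\begin{lem}\label{lem:surj}
The restriction of $\pi$ to $\Specinv(H)$ is surjective.
\end{lem}

\begin{proof}
The map $\pi$ is surjective because $D$ detects nilpotence. Given $\p$, let $\p^*$ be the kernel of the map $H\to\Gamma_\red\otimes H/\p$ induced by $\psi$. The target is a polynomial ring over a domain, so $\p^*$ is a homogeneous prime. It lies in $\p$ by the counit axiom and is invariant by coassociativity. It also contains every subcomodule of $H$ that lies in $\p$.

The ideal $I(X)$ is a subcomodule, being the kernel of $H\to[\one,(X^\vee\otimes X)|_D]$. Hence $\pi(\p)=\pi(\p^*)$.
\end{proof}

To prove injectivity we need enough objects. The idea is to lift a whole subcomodule of $H$ to a single morphism over $\Gamma$. The fiber of this morphism grows where the subcomodule vanishes, and Smith's idempotent detects the jump.

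\begin{prop}\label{prop:realize}
For each homogeneous $y\in H$ there is an $X\in\cK(\Gamma)$ with
\[\sigma(X)\cap\Specinv(H)=V(y)\cap\Specinv(H).\]
\end{prop}

\begin{proof}
If $y$ is nilpotent, take $X=\one$. Otherwise replace $y$ by $y^2$, so that both of its degrees are even. Write the $\Phi$-coaction on $y$ in homogeneous terms as
\[\sum_i\gamma_i\otimes y_i+\sum_j\nu_j\otimes y'_j,\]
where the $\gamma_i$ are linearly independent in $\Gamma_\red$ and the $\nu_j$ are nilpotent. Since $\Phi$ is even, all the terms commute. For a large power $q\geq2$ of $p$, the coaction on $y^q$ is therefore $\sum_i\gamma_i^q\otimes y_i^q$. Thus the subcomodule $\overline W\subseteq H$ generated by $y^q$ lies in the span of the $y_i^q$.

Let $J$ be an injective resolution of $k$ over $\Gamma$. Represent $y^q$ by a homogeneous cocycle in $(J^n)^D$, where $n$ is even, and let $W$ be the $\Gamma$-subcomodule it generates. Then $W$ is even, consists of cocycles, is trivial over $D$, and has finite dimension $m\ge1$. The inclusion $W\subseteq J^n$ defines a morphism $v$ in $\cK(\Gamma)$, which we complete to a triangle
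\[F\xrightarrow{\ \iota\ }M\xrightarrow{\ v\ }\one,\qquad M=W[-n].\]
Over $D$, the object $M$ is a sum of $m$ shifts of $\one$, and the components $v_1,\ldots,v_m\in H$ of $v$ span $\overline W$.

Let $e\in\FF_p[\Sigma_N]$ be the idempotent that Lemma \ref{lem:smith} attaches to $m$, and put
\[X=e\cdot F^{\otimes N}\in\cK(\Gamma).\]
Since $n$ and $W$ are even, the action of $\Sigma_N$ on $M^{\otimes N}$ involves no signs. Fix an invariant prime $\p$ and let $\cP=\rho^{-1}(\p)$. We now work over $D$.

Suppose that $y\notin\p$. Then some $v_i$ lies outside $\p$ and becomes invertible in the tt-category $\cK(D)/\cP$. There $F$ is isomorphic to the sum $M'$ of the other $m-1$ summands of $M$. By Lemma \ref{lem:smith}, $e$ acts as zero on $M'^{\otimes N}$. Hence $X\in\cP$, that is, $\p\notin\sigma(X)$.

Suppose that $y\in\p$. Invariance gives $y_i\in\p$ for all $i$, so $Q=\Kos((y_i)_i)$ is not in $\cP$. Lemma \ref{lem:tt}(c) gives $y_i^q\otimes Q=0$, and hence $v\otimes Q=0$. Thus $\iota\otimes Q$ is a split epimorphism. Changing one tensor factor at a time, we see that $\iota^{\otimes N}\otimes Q$ is also a split epimorphism. This map commutes with $e$, so $eM^{\otimes N}\otimes Q$ is a retract of $X\otimes Q$. By Lemma \ref{lem:smith}, $eM^{\otimes N}$ is a nonzero sum of shifts of $\one$. Hence $Q\in\thick(X)$, so $X\notin\cP$ and $\p\in\sigma(X)$.
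\end{proof}

\begin{thm}\label{thm:spc}
If $D$ is an admissible quotient of $\Gamma$, then
\[\pi:\Specinv(H(D))\to\Spc(\cK(\Gamma))\]
is a homeomorphism.
\end{thm}

\begin{proof}
The closed sets $V(y)\cap\Specinv(H)$ separate points and generate the topology. By Proposition \ref{prop:realize}, each is the preimage of a closed set $\supp(X)$. The continuous map $\pi$ is therefore an embedding, and it is onto by Lemma \ref{lem:surj}.
\end{proof}

Theorem \ref{main:A} follows from Theorem \ref{thm:spc}, Proposition \ref{prop:DB}, and \cite{Bal05}.

\begin{proof}[Proof of Theorem \ref{main:G}]
Proposition \ref{prop:adm} and Theorem \ref{thm:spc} show that (i) implies (ii). It is clear that (ii) implies (iii).

Suppose that $g:\Gamma\to K$ has order $p$, and let $D$ be any locally finite quotient. With $\Gamma'$ as in Proposition \ref{prop:adm}, choose a finite-dimensional graded subcomodule $V\subseteq\Gamma'$ on which $g$ acts nontrivially. After replacing $V$ by a high Frobenius twist, we may also assume that $V$ is trivial over $D$. Let $Q$ be the Steinberg module of $GL(V)=GL_n$, regarded as a graded $\Gamma$-comodule.

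By the Jordan normal form, the image of $g$ in $GL_n(K)$ is conjugate to an element of $GL_n(\FF_p)$. The Steinberg module is projective over $GL_n(\FF_p)$ \cite[Chapter 9]{Hum}, so $Q\otimes K$ is projective over $\langle g\rangle\cong\ZZ/p$. The trivial module is not a perfect complex over this group. Hence $\one\notin\thick(Q)$, and $Q$ lies in some prime of $\cK(\Gamma)$. On the other hand, $Q|_D$ is a nonzero sum of shifts of $\one$ and lies in no prime of $\cK(D)$. So (iii) fails.
\end{proof}

\section{The odd primary dual Steenrod algebra}

Let $p$ be odd, let $B$ be a quotient Hopf algebra of $A$, and put $D=D_B$. For a bigraded ring $R$ such as $H(D)$ or $R_B$, the \emph{perfection} $R^\perf$ is the colimit of the commutative ring $R_\red$ along Frobenius. It is graded by $\ZZ[1/p]^2$ and has the same homogeneous spectrum as $R$.

We use lower triangular matrices indexed by the nonnegative integers. They have two commuting ring endomorphisms,
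\[(\Fr N)_{ij}=N_{ij}^p,\qquad(\Sh N)_{ij}=N_{i+1,j+1}.\]
Let $\Xi$ be the matrix with $\Xi_{ij}=\xi_{i-j}^{p^j}$ for $i\geq j$, and let $\tau$ be the column $(\tau_i)$. Then $\Xi$ is the universal lower unitriangular matrix with $\Sh\Xi=\Fr\Xi$, and in matrix notation
\[\Delta\Xi=\Xi\otimes\Xi,\qquad\Delta\tau=\tau\otimes1+\Xi\otimes\tau.\]

For a graded quotient $C$ of $A$, say that a lower triangular matrix has \emph{shape} $C$ if it vanishes wherever $\Xi$ vanishes in $C$. Define columns of shape $C$ in the same way, using $\tau$. The terms of $\Delta\Xi_{ij}$ lie in distinct bidegrees, so all of them vanish in $C\otimes C$ if $\Xi_{ij}$ vanishes in $C$. The same holds for $\tau_i$. Hence the matrices of shape $C$ form a ring, which acts on the columns of shape $C$. This ring is stable under $\Sh$ and $\Fr$, and under $\Fr^{-1}$ if the coefficient ring is perfect.

Let $\mathbf b$ be the strictly lower triangular matrix with $b_{t,s}$ in position $(s+t,s)$, and let $\mathbf a$ be the column $(a_i)$. The definition of $R_B$ says that $\mathbf b$ and $\mathbf a$ have shape $D$ and satisfy
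\begin{equation}\label{matrix}
[\Fr^j\mathbf b,\Sh^j\mathbf b]=0\quad(j\ge1),\qquad(\Sh^j\mathbf b)(\Fr^{j+1}\mathbf a)=0\quad(j\ge0).
\end{equation}
Let $B_\red$ coact on $R_B$ by
\begin{equation}\label{coaction}
\mathbf b\mapsto(\Fr\Xi)\,\mathbf b\,(\Fr\Xi)^{-1},\qquad\mathbf a\mapsto\Xi\,\mathbf a.
\end{equation}
These formulas preserve \eqref{matrix} because $\Sh\Xi=\Fr\Xi$. They preserve shapes because $\Xi$ has shape $B$ and the matrices supported in positions $(i,j)$ with $i>2j$ form a two-sided ideal.

For $r\ge0$, consider the Hopf superalgebra
\[O_r=\FF_p[z^{1/p^r}]/(z^p)\otimes\Lambda(\theta),\]
where $z^{1/p^r}$ is an even primitive and $\theta$ is an odd primitive. Put $O=\bigcup_rO_r$. Modulo nilpotents, $H(O)$ is polynomial on $[\theta]$ and the classes $x_0(z^{1/p^j})$ for $j\ge0$. Let $\varepsilon:H(O)\to\FF_p$ be the ring map sending $[\theta]$ and $x_0(z)$ to $1$ and the other generators to $0$.

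\begin{lem}\label{lem:DK}
For every perfect commutative $\FF_p$-algebra $L$, the rule $\varphi\mapsto\varepsilon\circ\varphi_*$ is a bijection
\[\Hom_{\mathrm{Hopf}/L}(D\otimes L,O\otimes L)\cong\Hom_{\mathrm{ring}}(H(D),L).\]
\end{lem}

\begin{proof}
We use the first main theorem of Drupieski and Kujawa \cite{DK}, which extends \cite{SFBb} to supergroups. It concerns the Hopf superalgebra
\[\mathbb P_{r+1}=\FF_p[u_0,\ldots,u_r,v]/(u_0^p,\ldots,u_{r-1}^p,\,u_r^p+v^2),\]
in which $v$ is an odd primitive and $\mathbb P_{r+1}/(v^2)$ is dual to $O_r$. Let $\Spec C$ be an infinitesimal unipotent supergroup scheme of height at most $r+1$, and let $V$ be the affine scheme of Hopf maps $\mathbb P_{r+1}\to C^*$. The theorem states that their natural map from the part of $H(C)$ of even total degree to $\FF_p[V]$ has nil kernel, and that its image contains all $p^{r+1}$th powers. It therefore induces a bijection $V(L)\cong\Hom_{\mathrm{ring}}(H(C),L)$. By its construction \cite[\S4.2]{DK}, it sends the point dual to a Hopf map $\varphi:C\otimes L\to O_r\otimes L$ to $\varepsilon\circ\varphi_*$. (A different choice of signs for the generators of $H(O_r)$ is absorbed by changing the signs of $z$ and $\theta$.)

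Apply this to the sub-Hopf algebra $C\subseteq D$ generated by the $\xi_i$ and $\tau_i$ with $i\le n$, for any $r\ge n$. The square of an odd primitive of $C^*\otimes L$ is an even primitive. It vanishes on each $\xi_i$, because $\Delta\xi_i$ involves no odd elements, and so it is zero. Every point of $V(L)$ therefore kills $v^2$ and comes from a map $C\otimes L\to O_r\otimes L$. Now take the colimit over $r$ and then the limit over $n$.
\end{proof}

\begin{lem}\label{lem:homs}
For $L$ perfect there is a natural bijection
\[\Hom_{\mathrm{Hopf}/L}(D\otimes L,O\otimes L)\cong\Hom_{\mathrm{ring}}(R_B,L).\]
Under it, $\varphi(\tau)=\theta\mathbf a$, and the coefficient of $z$ in $\varphi(\Xi)$ is $\Fr^{-1}\mathbf b$.
\end{lem}

\begin{proof}
A Hopf map $\varphi:D\otimes L\to O\otimes L$ amounts to a unitriangular matrix $Y(z)=\varphi(\Xi)$ and a column $\theta w(z)=\varphi(\tau)$, both of shape $D$, such that
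\begin{gather*}
\Sh Y=\Fr Y,\qquad Y(z+z')=Y(z)Y(z'),\\
(\theta+\theta')w(z+z')=\theta w(z)+\theta'Y(z)w(z').
\end{gather*}
The last equation says that $w$ is a constant column $\mathbf a$ with $Y\mathbf a=\mathbf a$.

The second equation makes each finite upper left corner of $Y$ a representation of a Frobenius kernel of the additive group. By \cite[\S1]{SFBa}, it is equivalent to a unique factorization into truncated exponentials
\[Y=\prod_{j\ge0}\exp(z^{1/p^j}N_j).\]
Here the $N_j$ are commuting strictly lower triangular matrices over $L$ with $N_j^p=0$, and each finite corner of $N_j$ vanishes for large $j$. The matrix $N_j$ is the coefficient of $z^{1/p^j}$ in $Y$.

Since $z^p=0$, the equation $\Sh Y=\Fr Y$ holds exactly when $\Sh N_j=\Fr N_{j+1}$ for all $j$. Putting $\mathbf b=\Fr N_0$, this becomes
\begin{equation}\label{Nj}
N_j=\Fr^{-j-1}\Sh^j\mathbf b.
\end{equation}
Given \eqref{Nj}, the matrix $Y$ has shape $D$ exactly when $\mathbf b$ does. In that case the condition on corners is automatic, since $b_{t,s+j}=0$ for $j\ge t$. Next,
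\[[N_i,N_{i+j}]=\Fr^{-i-j-1}\Sh^i[\Fr^j\mathbf b,\Sh^j\mathbf b],\]
so the $N_j$ commute exactly when the first relations of \eqref{matrix} hold. Finally, $Y\mathbf a=\mathbf a$ means that $N_j\mathbf a=0$ for all $j$, and these are the second relations of \eqref{matrix}.

It remains to show that the conditions $N_j^p=0$ follow from the others. By \eqref{Nj} it suffices to treat $N_0$. Since $L$ embeds in a product of perfect fields, we may assume that it is a field, and also that $N_0\ne0$. The matrix $Y'=\sum_jz^{1/p^j}N_j$ satisfies $\Sh Y'=\Fr Y'$. So $Y'_{ij}=(\xi'_{i-j})^{p^j}$ for $i>j$, where the $\xi'_n=Y'_{n0}$ are nilpotent. The matrices $Y'(z)$ and $Y'(z')$ commute, and the $(n,0)$ entry of their commutator gives \eqref{wedge} for the $\xi'_n$. By Lemma \ref{lem:wedge}, there is an $m$ such that $(N_0)_{ij}\ne0$ forces $i-j\ge m$ and $j<2m$. Hence $N_0^3=0$, which suffices because $p\ge3$.
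\end{proof}

\begin{proof}[Proof of Theorem \ref{main:R}]
By Lemmas \ref{lem:DK} and \ref{lem:homs}, the rings $H(D)^\perf$ and $R_B^\perf$ represent the same functor on perfect rings, so they are isomorphic. To compare gradings and coactions, we follow three natural actions on the set of Hopf maps $\varphi$. Let $\mu\in L^\times$.

The automorphism of $D\otimes L$ given by $\mu^d$ in degree $d$ records the internal grading of $H(D)$. It multiplies $Y_{ij}$ by $\mu^{2(p^i-p^j)}$. It therefore multiplies $b_{t,s}$ by $\mu^{2p^{s+1}(p^t-1)}$, and it multiplies $a_i$ by $\mu^{2p^i-1}$.

The automorphism $z\mapsto\mu^{2/p}z$, $\theta\mapsto\mu\theta$ of $O\otimes L$ multiplies $\varepsilon$ by $\mu^n$ on $H^n(O)$, so it records the cohomological grading. It multiplies $\mathbf b$ by $\mu^2$ and $\mathbf a$ by $\mu$.

Conjugation by a point $g:B_\red\to L$ records the coaction on $H(D)$. It replaces $Y$ by $g(\Xi)Yg(\Xi)^{-1}$ and $\mathbf a$ by $g(\Xi)\mathbf a$, which is \eqref{coaction}.

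The isomorphism thus respects both gradings and the perfected coactions. It identifies the invariant homogeneous primes of $H(D)$ with those of $R_B$, and Theorem \ref{main:A} gives the last assertion.
\end{proof}

\begin{cor}
For $p$ odd, $\Ext_B^{**}(\FF_p,\FF_p)$ has the same perfection as the subring of $R_B$ invariant under \eqref{coaction}.
\end{cor}

\begin{proof}
By \cite[Theorem B]{Pal26}, restriction is an $F$-isomorphism from $H(B)$ to the invariants of $H(D)$. An element of $H(D)$ or $R_B$ that is invariant modulo nilpotents has an invariant $p^n$th power for some $n$. Taking invariants therefore commutes with perfection, and Theorem \ref{main:R} applies.
\end{proof}

\begin{rem}
Setting $b_{1,0}=b_{2,1}=1$ and all other generators to zero solves \eqref{R1} and \eqref{R2}. So $b_{1,0}b_{2,1}$ is not nilpotent in $R_A$, in agreement with Wilkerson's example \cite{Wil}. At $p=2$ the corresponding product vanishes in Palmieri's ring \cite{Pal99}.
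\end{rem}

\appendix
\section{Smith's idempotents}

The following lemma is due to Jeff Smith; see \cite[Appendix C]{Rav}. We include the short proof.

\begin{lem}\label{lem:smith}
Let $m\ge1$ and $N=(p-1)\binom{m+1}2$. There is an idempotent $e\in\FF_p[\Sigma_N]$ such that, for every finite-dimensional $k$-vector space $V$, we have $eV^{\otimes N}\ne0$ if and only if $\dim V\ge m$.
\end{lem}

\begin{proof}
Consider the Young diagram with rows of lengths $(p-1)m,(p-1)(m-1),\ldots,p-1$. A box with leg length $l$ has arm length between $(p-1)l$ and $(p-1)l+p-2$. Its hook length thus lies between $pl+1$ and $pl+p-1$, so the product $h$ of all hook lengths is prime to $p$.

The Young symmetrizer $c$ satisfies $c^2=hc$, so $c/h$ is an idempotent of $\ZZ_{(p)}[\Sigma_N]$. Its image on $(\ZZ_{(p)}^d)^{\otimes N}$ is a free direct summand. The rank of this summand is the dimension of the corresponding Schur functor applied to $\mathbb Q^d$, which is nonzero exactly when $d\ge m$. Let $e$ be the reduction of $c/h$ modulo $p$.
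\end{proof}

\begin{thebibliography}{BIKP22}
\bibitem[AM74]{AM} J. F. Adams and H. R. Margolis, \emph{Sub-Hopf-algebras of the Steenrod algebra}, Proc. Cambridge Philos. Soc. 76 (1974).
\bibitem[Bal05]{Bal05} P. Balmer, \emph{The spectrum of prime ideals in tensor triangulated categories}, J. Reine Angew. Math. 588 (2005).
\bibitem[Bal10]{Bal10} P. Balmer, \emph{Spectra, spectra, spectra}, Algebr. Geom. Topol. 10 (2010).
\bibitem[Bal18]{Bal18} P. Balmer, \emph{On the surjectivity of the map of spectra associated to a tensor-triangulated functor}, Bull. Lond. Math. Soc. 50 (2018).
\bibitem[Ben01]{Ben} C. P. Bendel, \emph{Cohomology and projectivity of modules for finite group schemes}, Math. Proc. Cambridge Philos. Soc. 131 (2001).
\bibitem[BCR97]{BCR} D. Benson, J. Carlson, and J. Rickard, \emph{Thick subcategories of the stable module category}, Fund. Math. 153 (1997).
\bibitem[BIKP18]{BIKP18} D. Benson, S. Iyengar, H. Krause, and J. Pevtsova, \emph{Stratification for module categories of finite group schemes}, J. Amer. Math. Soc. 31 (2018).
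\bibitem[BIKP21]{BIKP21} D. Benson, S. Iyengar, H. Krause, and J. Pevtsova, \emph{Detecting nilpotence and projectivity over finite unipotent supergroup schemes}, Selecta Math. 27 (2021).
\bibitem[BIKP22]{BIKP22} D. Benson, S. Iyengar, H. Krause, and J. Pevtsova, \emph{Stratification and duality for unipotent finite supergroup schemes}, in Equivariant Topology and Derived Algebra, Cambridge Univ. Press, 2022; arXiv:2010.10430.
\bibitem[DHS88]{DHS} E. Devinatz, M. Hopkins, and J. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988).
\bibitem[DK21]{DK} C. Drupieski and J. Kujawa, \emph{Support schemes for infinitesimal unipotent supergroups}, Adv. Math. 384 (2021); arXiv:1811.04840.
\bibitem[FP07]{FP} E. Friedlander and J. Pevtsova, \emph{$\Pi$-supports for modules for finite group schemes}, Duke Math. J. 139 (2007).
\bibitem[HS98]{HS} M. Hopkins and J. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).
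\bibitem[HP01]{HP} M. Hovey and J. Palmieri, \emph{Stably thick subcategories of modules over Hopf algebras}, Math. Proc. Cambridge Philos. Soc. 130 (2001).
\bibitem[Hum06]{Hum} J. Humphreys, \emph{Modular Representations of Finite Groups of Lie Type}, Cambridge Univ. Press, 2006.
\bibitem[Lan73]{Lan} P. Landweber, \emph{Associated prime ideals and Hopf algebras}, J. Pure Appl. Algebra 3 (1973).
\bibitem[Lit24]{Lit} C. Litterell, \emph{Tensor triangular geometry of modules over the mod 2 Steenrod algebra}, arXiv:2409.10731.
\bibitem[Mas05]{Mas} A. Masuoka, \emph{The fundamental correspondences in super affine groups and super formal groups}, J. Pure Appl. Algebra 202 (2005).
\bibitem[May70]{May} J. P. May, \emph{A general algebraic approach to Steenrod operations}, Lecture Notes in Math. 168, Springer, 1970.
\bibitem[MM65]{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).
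\bibitem[Pal99]{Pal99} J. Palmieri, \emph{Quillen stratification for the Steenrod algebra}, Ann. of Math. 149 (1999).
\bibitem[Pal01]{Pal01} J. Palmieri, \emph{Stable homotopy over the Steenrod algebra}, Mem. Amer. Math. Soc. 151 (2001).
\bibitem[Pal26]{Pal26} J. Palmieri, \emph{Toward Quillen stratification for the odd primary Steenrod algebra}, arXiv:2611.04013.
\bibitem[QV72]{QV} D. Quillen and B. Venkov, \emph{Cohomology of finite groups and elementary abelian subgroups}, Topology 11 (1972).
\bibitem[Rav92]{Rav} D. Ravenel, \emph{Nilpotence and Periodicity in Stable Homotopy Theory}, Ann. of Math. Stud. 128, 1992.
\bibitem[Ser65]{Ser} J.-P. Serre, \emph{Sur la dimension cohomologique des groupes profinis}, Topology 3 (1965).
\bibitem[SFB97a]{SFBa} A. Suslin, E. Friedlander, and C. Bendel, \emph{Infinitesimal 1-parameter subgroups and cohomology}, J. Amer. Math. Soc. 10 (1997).
\bibitem[SFB97b]{SFBb} A. Suslin, E. Friedlander, and C. Bendel, \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. 10 (1997).
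\bibitem[Tak72]{Tak} M. Takeuchi, \emph{A correspondence between Hopf ideals and sub-Hopf algebras}, Manuscripta Math. 7 (1972).
\bibitem[Wil81]{Wil} C. Wilkerson, \emph{The cohomology algebras of finite dimensional Hopf algebras}, Trans. Amer. Math. Soc. 264 (1981).
\end{thebibliography}

\end{document}
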